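# The center of the Hecke category, the full twist, and Hilbert schemes of points on $\mathbb C^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the derived Drinfel'd center of $\mathsf{Ch}^b(\mathsf{SBim}_n)$ with the category of $2$-periodic equivariant perfect complexes on $\mathsf{Hilb}_n(\mathbb C^2)$, in such a way that convolution becomes the tensor product and the full twist becomes $\mathcal O(1)$. This strengthens Ho and Li's description of the categorical trace. We deduce the $2$-periodic Gorsky–Neguț–Rasmussen conjecture on $\mathsf{Hilb}_n(\mathbb C^2)$, including its full twist clause, for both ordinary and $y$-ified HOMFLY-PT homology. We also show that the original, monoidal form of the conjecture, which concerns the flag Hilbert scheme, is false for every $n\ge3$.

## 1. Introduction

### 1.1. Motivation

Let $\mathsf H=\mathsf{Ch}^b(\mathsf{SBim}_n)$ and $X=\mathsf{Hilb}_n(\mathbb C^2)$. Ho and Li [HL] identified the trace of $\mathsf H$ with the category of $2$-periodic equivariant complexes on $X$ supported over the $x$-axis. They deduced parts (a)–(c) of the Gorsky–Neguț–Rasmussen conjecture, in a $2$-periodic form of [GKS, Conjecture 7.2]. Their equivalence carries no multiplicative information, and three questions remain.

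1. What is the product on the center of $\mathsf H$, and how does the center act on the trace? In particular, does the full twist act by $\mathcal O(1)$?
2. Is the $y$-ified homology of [GH] the cohomology of a complex on $X$, as predicted in [GKS, Conjecture 7.7]?
3. Is the original conjecture [GNR, Conjecture 1.1] true? It predicts a fully faithful monoidal functor from sheaves on the dg flag Hilbert scheme to $K^b(\mathsf{SBim}_n)$.

We answer the first two questions in the $2$-periodic setting, and we answer the third negatively.

The closest earlier results are the following. An equivalence of plain categories between the center and sheaves on $X$ is announced in [HL, §1.5]. Oblomkov and Rozansky [OR1, OR3] attach to each braid a $2$-periodic complex on $X$ that computes HOMFLY-PT homology and has the full twist property. They work in a category of matrix factorizations whose equivalence with $\mathsf H$ is conjectural there, and the comparison of their deformed theory with $y$-ified homology is [OR2, Conjecture 7.1.1]. Gorsky and Hogancamp [GH], building on [EH1], realized the $y$-ified homology of positive powers of the full twist on $X$. Their computation is one of our main inputs.

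### 1.2. The approach

The idea of recovering $X$ from powers of the full twist comes from [GNR, GH]. We carry it out inside the center, and find that the kernel of convolution has the same cohomology sheaves as the kernel of the tensor product.

A periodic complex is not determined by its cohomology sheaves, so the two products might still differ by higher terms. We remove these one at a time, imitating Lazard's linearization of commutative formal group laws [L].

For the third question, we compute conjugation by a pure braid on its own reduced homology. The answer is an analogue of Sarkar's formula for moving a basepoint in link Floer homology [S, Z]. For the braid $\sigma_2\sigma_1^2\sigma_2$ this operator is unipotent and nontrivial, which rules out a braiding on the Jucys–Murphy subcategory.

### 1.3. Notation and conventions

We work over $\mathbb C\cong\overline{\mathbb Q}_\ell$. Put $W=S_n$, $R=\mathbb C[x_1,\dots,x_n]$, $R^e=\mathbb C[x,x']$ and $S=\mathbb C[x,y]$. Let $V$ be the permutation representation of $W$.

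Categories are dg categories linear over graded complexes, and functors are derived. We write $\operatorname{Hom}$ for the bigraded complex of morphisms and $\operatorname{Hom}^*$ for its cohomology. The (internal, cohomological) degrees of the variables are
$$\deg x_i=(1,0),\qquad \deg\theta_i=(1,-1),\qquad \deg y_i=(-1,2),$$
and $q$ is the shift raising internal degree by one. In [HL] the cohomological grading is sheared, the internal grading is doubled, and odd shifts are allowed. The last convention only replaces each category by two copies of itself.

The torus $\mathbb T=\mathbb G_m^2$ gives $x_i$ weight $q$ and $y_i$ weight $t$. Let $\mathcal X$ be a smooth quasi-projective $\mathbb T$-variety, or its stack quotient by a finite group. Let $u$ have weight $qt$ and cohomological degree $-2$. Set
$$D(\mathcal X)=\mathsf{QCoh}(\mathcal X/\mathbb T),\qquad D(\mathcal X)^{\rm per}=\mathbb C[u^{\pm1}]\text{-}\mathsf{Mod}(D(\mathcal X)).$$
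The compact objects of the second category form $\mathsf{Perf}(\mathcal X)^{\rm per}$. We denote $F[u^{\pm1}]$ again by $F$. Taking the part of $t$-weight zero identifies $D(\mathrm{pt})^{\rm per}$ with graded complexes, and gives $x_i,y_i$ the degrees above.

### 1.4. The main players

Let $R_\beta\in\mathsf H$ be the Rouquier complex of a braid $\beta$. We take $R_{\sigma_i}=[R\otimes_{R^{s_i}}R\to R]$, in cohomological degrees $0$ and $1$. For the full twist braid $\mathrm{ft}$, put $\mathrm{FT}=q^{-\binom n2}R_{\rm ft}$.

Let $\mathrm{HH}^j(M)$ be the complex obtained by applying the $j$-th Hochschild cohomology to each term of $M$. It agrees with termwise Hochschild homology $\mathrm{HH}_{n-j}(M)$ up to a shift. The cohomology of $\mathrm{HH}^j(R_\beta)$ is $\mathrm{HHH}^j(\beta)$.

Let $w$ be the permutation of $\beta$. By [GH], $R_\beta$ carries anticommuting square-zero homotopies $h_i$ with $[d,h_i]=x_{w(i)}-x_i'$. For a cycle $c$ of $w$, put $h_c=\sum_{i\in c}h_i$. The $y$-ified homology is
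$$\mathrm{HY}^j(\beta)=H^*\Big(\mathrm{HH}^j(R_\beta)[y_c],\ d+\sum_c y_ch_c\Big).$$
It is a module over $\mathbb C[x_c,y_c]$, and hence over $S$ by sending $x_i,y_i$ to $x_c,y_c$ for $i\in c$.

We write $\mathsf{Tr}(\mathsf H)$ and $\mathsf Z(\mathsf H)$ for the derived trace and center relative to graded complexes. They come with functors $\mathsf{tr}:\mathsf H\to\mathsf{Tr}(\mathsf H)$ and $\mathsf z:\mathsf Z(\mathsf H)\to\mathsf H$. The product on the center is $\star$.

Finally, $\mathcal T$ is the tautological bundle on $X$, $\mathcal O(1)=\det\mathcal T$, and $X_0\subset X$ is the locus of subschemes supported on the $x$-axis.

### 1.5. The main results

The complex $\mathrm{FT}$ lifts to an invertible object $L\in\mathsf Z(\mathsf H)$; see §2.4.

**Theorem 1.5.1.** *There is an equivalence $\Theta:\mathsf Z(\mathsf H)\to\mathsf{Perf}(X)^{\rm per}$ with the following properties.*

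1. *There is an isomorphism of bifunctors $\Theta(E\star E')\simeq\Theta(E)\otimes\Theta(E')$.*
2. *$\Theta(\mathbf 1)\simeq\mathcal O$ and $\Theta(L)\simeq\mathcal O(1)$.*
3. *$\Theta$ identifies $\mathsf{Tr}(\mathsf H)\subset\mathsf Z(\mathsf H)$ with the complexes supported on $X_0$, and $\Theta\,\mathsf{tr}(M\otimes \mathsf zE)\simeq\Theta\,\mathsf{tr}(M)\otimes\Theta(E)$ naturally in $M$ and $E$.*

Define $\mathcal F_\beta=\Theta(\mathsf{tr}\,R_\beta)\otimes\mathcal O(1)$.

**Theorem 1.5.2.** *For every braid $\beta$ there is an object $\widetilde{\mathcal F}_\beta\in\mathsf{Perf}(X)^{\rm per}$ with an action of $\mathbb C[y_c]$, whose derived reduction modulo the $y_c$ is $\mathcal F_\beta$. These objects have the following properties.*

*(a) Up to a shift depending only on $n$ and $j$,*
$$\mathrm{HHH}^j(\beta)\cong H^*(X,\mathcal F_\beta\otimes\wedge^j\mathcal T^\vee),\qquad \mathrm{HY}^j(\beta)\cong H^*(X,\widetilde{\mathcal F}_\beta\otimes\wedge^j\mathcal T^\vee).$$

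*(b) The first isomorphism is $R^W$-linear and the second is $S^W$-linear.*

*(c) Both objects are supported on subschemes whose underlying cycle has the form $\sum_c|c|\,p_c$ with $p_c\in\mathbb C^2$. For $\mathcal F_\beta$ the points $p_c$ lie on the $x$-axis.*

*(d) $\mathcal F_{\beta\cdot\rm ft}\simeq q^{\binom n2}\mathcal F_\beta\otimes\mathcal O(1)$ and $\widetilde{\mathcal F}_{\beta\cdot\rm ft}\simeq q^{\binom n2}\widetilde{\mathcal F}_\beta\otimes\mathcal O(1)$.*

Let $\mathrm{FT}_k$ be the full twist on the first $k$ strands.

**Theorem 1.5.3.** *Let $n\ge3$. The triangulated monoidal subcategory of $K^b(\mathsf{SBim}_n)$ generated by the grading shifts of the $\mathrm{FT}_k^{\pm1}$ admits no braiding. Conjecture 1.1 of [GNR] is false for these $n$, and so is its $2$-periodic version.*

**Remark 1.5.4.** Property (d) is not claimed in [HL], and it fails with the normalization used there. Those sheaves compute $\mathrm{HH}_\alpha$ as $\operatorname{Hom}(\wedge^\alpha\mathcal T,-)$, so (d) would identify $\mathrm{HH}_0(R_\beta)$ with a shift of $\mathrm{HH}_n(R_{\beta\cdot\rm ft})$. For $n=2$ and $\beta=\sigma_1$, only the first complex is acyclic.

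**Remark 1.5.5.** Theorem 1.5.1 identifies the products. It does not compare associativity constraints or braidings, which Rozansky–Witten theory [RW] suggests are different. We also do not decide whether each individual $\mathcal F_\beta$ lifts to a non-periodic complex.

### 1.6. An outline of the paper

In §2 we relate the center to $y$-ification and compute the powers of $L$. Theorems 1.5.1 and 1.5.2 are proved in §3 and §4. Theorem 1.5.3 is proved in §5, which uses nothing from §§2–4 except Lemma 3.2.1.

## 2. The Drinfel'd center and $y$-ification

We describe the center by modules over $S\rtimes W$ and find the modules corresponding to the powers of the full twist.

### 2.1. The trace: a recollection

Put $\widehat{\mathsf H}=\mathsf{Ind}(\mathsf H)$. Consider the dg algebras with zero differential
$$\mathcal A=\mathbb C[x,\theta]\rtimes W,\qquad \mathcal B=S\rtimes W.$$
Let $U$ be the $\mathcal A$-module $H^0(\mathcal A)=R\rtimes W$. For a representation $\nu$ of $W$, let $U_\nu=\nu\otimes R$.

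**Theorem 2.1.1** ([HL, §§2.7–2.10, 3.2–3.3, 4.1, 5.3]; see also [GHW, Theorem 1.3]).

*(a) There is an equivalence $\mathsf Z(\widehat{\mathsf H})\simeq\mathsf{Tr}(\widehat{\mathsf H})$ under which $\mathsf{tr}$ is left adjoint to $\mathsf z$. The compact objects form $\mathsf{Tr}(\mathsf H)$. The objects $E$ with $\mathsf zE\in\mathsf H$ form $\mathsf Z(\mathsf H)$, and they are dualizable.*

*(b) $\operatorname{End}(\mathsf{tr}\,\mathbf 1)\simeq\mathcal A$, and $\operatorname{Hom}(\mathsf{tr}\,\mathbf 1,-)$ identifies $\mathsf Z(\widehat{\mathsf H})$ with dg $\mathcal A$-modules. The natural map from the Hochschild homology of $R$ to $\operatorname{End}^*(\mathsf{tr}\,\mathbf 1)$ is the inclusion $\mathbb C[x,\theta]\subset\mathcal A$.*

*(c) The functor $\kappa=\operatorname{Hom}(U,-)$ identifies $\mathcal A$-modules having finitely generated cohomology with perfect $\mathcal B$-modules. It sends $U_\nu$ to $\nu\otimes S$. Perfect $\mathcal A$-modules correspond to the modules on which the $y_i$ act nilpotently.*

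*(d) There is a character $\varepsilon$ of $W$ such that each functor $\mathrm{HH}_\alpha$ is isomorphic, up to a shift, to $\operatorname{Hom}(U_{\wedge^\alpha V\otimes\varepsilon},\mathsf{tr}(-))$.*

These statements remain true after twisting by the automorphism $w\mapsto\operatorname{sgn}(w)w$ of $\mathcal A$. We use this freedom in §2.4.

### 2.2. The small center

**Proposition 2.2.1.** *The functor $\kappa$ is an equivalence from $\mathsf Z(\mathsf H)$ to perfect $\mathcal B$-modules.*

*Proof.* The Rouquier complexes of positive permutation braids generate $\mathsf H$. They can be ordered $\Delta_1,\dots,\Delta_N$ so that $\operatorname{End}(\Delta_a)\simeq R$ and $\operatorname{Hom}(\Delta_a,\Delta_b)\simeq0$ for $a>b$ [LW, GHW].

It follows that $M\in\widehat{\mathsf H}$ is compact if and only if every $\operatorname{Hom}^*(\Delta_a,M)$ is finitely generated over $R$. Necessity is clear. For sufficiency, replace $M$ by the cone of $\operatorname{Hom}(\Delta_a,M)\otimes_R\Delta_a\to M$, successively for $a=N,\dots,1$. Each step changes $M$ by a compact object, and the final object is zero.

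The monoidal category $\mathsf H$ is $R^W$-linear, so $R^W$ acts on the identity functor of $\mathsf Z(\widehat{\mathsf H})$ compatibly with $\mathsf z$. We have $\operatorname{Hom}(\Delta_a,\mathsf zE)=\operatorname{Hom}(\mathsf{tr}\,\Delta_a,E)$, and each $\mathsf{tr}\,\Delta_a$ is a perfect $\mathcal A$-module. Thus $\mathsf zE$ is compact exactly when $\operatorname{Hom}^*(\mathsf{tr}\,\mathbf 1,E)$ is finitely generated over $R^W$. Now apply Theorem 2.1.1(c). ∎

### 2.3. $y$-ified complexes as a centralizer

Let
$$\mathsf Y=\mathsf{Fun}_{R^e\text{-}\mathsf{Mod}}(R\text{-}\mathsf{Mod},\widehat{\mathsf H})$$
be the centralizer of $R\text{-}\mathsf{Mod}$ in $\widehat{\mathsf H}$. The functor $\mathsf z$ is a composite of monoidal functors
$$\mathsf Z(\widehat{\mathsf H})\xrightarrow{\ \mathsf{res}\ }\mathsf Y\longrightarrow\widehat{\mathsf H}.$$

An object of $\mathsf Y$ is an $R$-module object in the $R^e$-linear category $\widehat{\mathsf H}$. So $\mathsf Y\simeq\widehat{\mathsf H}\otimes_{R^e}R$, and the second arrow has the left adjoint $i=R\otimes_{R^e}-$. The left adjoint $\mathsf{ind}$ of $\mathsf{res}$ is the canonical functor $\widehat{\mathsf H}\otimes_{R^e}R\to\mathsf{Tr}(\widehat{\mathsf H})$. Indeed, both centralizers are obtained from the corresponding cyclic bar constructions by passing to right adjoints [BN, HL]. In particular $\mathsf{tr}=\mathsf{ind}\circ i$.

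Objects $E\in\mathsf Z(\mathsf H)$ are dualizable, so we have the natural projection formula
$$\mathsf{ind}(N\otimes\mathsf{res}\,E)\simeq\mathsf{ind}(N)\star E.\tag{2.3.1}$$
For the same reason, $\mathsf{tr}(M\otimes\mathsf zE)\simeq\mathsf{tr}(M)\star E$.

Resolve $R$ by the Koszul algebra $R^e[\xi_1,\dots,\xi_n]$, with $d\xi_i=x_i-x_i'$. Suppose that it acts on two bounded complexes $N,N'$ of Soergel bimodules. The Koszul resolution of its diagonal bimodule over $R^e$ gives
$$\operatorname{Hom}_{\mathsf Y}(N,N')\simeq\Big(\operatorname{Hom}_{\mathsf H}(N,N')[y],\ d+\sum_i y_i[\xi_i,-]\Big).\tag{2.3.2}$$
In particular $\operatorname{End}^*_{\mathsf Y}(\mathbf 1)=S$. The action of $S$ in (2.3.2) is also given by tensoring with endomorphisms of $\mathbf 1$, because precomposition with an object of $\mathsf Z(R\text{-}\mathsf{Mod})$ is tensor product with its image in $\mathsf Y$.

For a pure braid $\beta$, let $\xi_i$ act on $R_\beta$ by $h_i$. Then $\operatorname{Hom}^*_{\mathsf Y}(\mathbf 1,R_\beta)=\mathrm{HY}^0(\beta)$.

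Replacing all $y_i$ by $-y_i$ does not change the isomorphism class of a bigraded $S$-module, so we do not track this sign.

**Lemma 2.3.3.** *We have $\mathsf{ind}(\mathbf 1)\simeq U$, and $H^*\kappa(E)\cong\operatorname{Hom}^*_{\mathsf Y}(\mathbf 1,\mathsf{res}\,E)$ as $S$-modules.*

*Proof.* The subcategory of $\mathsf Y$ generated under colimits by the shifts of $i(\mathbf 1)$ is the category of modules over $R\otimes_{R^e}R=\mathbb C[x,\theta]$. It contains $\mathbf 1$ as the module $R$. On this subcategory $\mathsf{ind}$ is base change to $\mathcal A$, which is $t$-exact by Theorem 2.1.1(b). Hence $\mathsf{ind}(\mathbf 1)=H^0(\mathcal A)=U$.

Over either algebra, the classes $y_i$ are the components of the first Postnikov invariant $H^0\to H^{-1}[2]=\bigoplus_i\theta_iH^0[2]$ of the free module. Thus $\mathsf{ind}$ induces the inclusion $S\subset\mathcal B$ on endomorphisms. The second claim follows by adjunction. ∎

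### 2.4. Powers of the full twist

By [EH2], $\mathrm{FT}$ lifts to the ordinary Drinfel'd center of $K^b(\mathsf{SBim}_n)$. So conjugation by $\mathrm{FT}$ preserves $\mathsf{SBim}_n$ and is monoidally isomorphic to the identity there. The morphism complexes of $\mathsf{SBim}_n\subset\mathsf H$ lie in cohomological degree zero, so this isomorphism is automatically homotopy coherent. It extends to the stable envelope $\mathsf H$ and defines an invertible lift $L\in\mathsf Z(\mathsf H)$.

Let $J=\bigcap_{i<j}(x_i-x_j,y_i-y_j)\subset S$.

**Theorem 2.4.1** ([GH]). *With our normalization of $\mathrm{FT}$, there are isomorphisms of bigraded $S$-modules $\mathrm{HY}^0(\mathrm{FT}^k)\cong J^k$ for all $k\ge0$.*

**Proposition 2.4.2.** *After twisting by the sign character if necessary, $H^*\kappa(L^k)\cong J^k\otimes\operatorname{sgn}^k$ as $\mathcal B$-modules for all $k\ge0$. Moreover $\operatorname{End}^*_{\mathsf Z(\mathsf H)}(\mathbf 1)=S^W$, and this ring acts on every $H^*\kappa(E)$ by multiplication.*

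*Proof.* An $R$-module structure on $\mathrm{FT}^k$ is a map of $R^e$-algebras $R\to\operatorname{End}(\mathrm{FT}^k)\simeq R$, so it is unique. Lemma 2.3.3 therefore gives $H^*\kappa(L^k)\cong\mathrm{HY}^0(\mathrm{FT}^k)$ over $S$, for every $k\in\mathbb Z$.

Since $\operatorname{Aut}_S(J^k)=\mathbb C^\times$, for $k\ge0$ this is the $\mathcal B$-module $J^k\otimes\varepsilon_k$ for some character $\varepsilon_k$. Choose the twist so that $\varepsilon_0$ is trivial. Then $\mathbf 1\simeq U_{\rm triv}$. The last assertion follows because $\mathsf{res}$ is monoidal.

It remains to find $\varepsilon_k$, and we may assume $n\ge2$. The module $\operatorname{Hom}^*_{\mathsf H}(\mathrm{FT},\mathbf 1)$ is free of rank one over $R$ [LW]. By (2.3.2) and parity, $H^*\kappa(L^{-1})$ is free of rank one over $S$. So $L^{-1}$ is a shift of $U_{\rm triv}$ or of $U_{\rm sgn}$. The first is impossible, since $\mathrm{FT}^{-1}$ is not a shift of $\mathbf 1$. Ignoring gradings, we obtain $S^W$-linear isomorphisms
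$$(J^{k+1}\otimes\varepsilon_{k+1})^W\cong\operatorname{Hom}^*(\mathbf 1,L^{k+1})\cong\operatorname{Hom}^*(L^{-1},L^k)\cong(J^k\otimes\varepsilon_k\otimes\operatorname{sgn})^W.$$

Restrict to configurations of distinct points, where $W$ acts freely and $J$ is the unit ideal. The isomorphism gives an invertible function on this open subset of $\mathbb A^{2n}$ that transforms by $\varepsilon_{k+1}\varepsilon_k\operatorname{sgn}$. The complement has codimension two, so the function is constant. Hence $\varepsilon_{k+1}=\varepsilon_k\operatorname{sgn}$. ∎

## 3. Convolution as a tensor product on the Hilbert scheme

We first transport $\star$ to $X$ by the McKay correspondence. We then correct the equivalence so that $\star$ becomes the tensor product.

### 3.1. The McKay correspondence: a recollection

Let $\mathcal P$ be the Procesi bundle, and put $\Gamma_k=H^0(X,\mathcal O(k))$.

**Theorem 3.1.1** ([BKR, H1, H2, K]). *The functor $\Phi=R\Gamma(X,\mathcal P\otimes-)$ is an $S^W$-linear equivalence $D(X)\to D(\mathbb A^{2n}/W)$, with*
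$$\Phi(\mathcal O(k))=J^k\otimes\operatorname{sgn}^k\quad(k\ge0),\qquad \Phi(\wedge^\alpha\mathcal T^\vee)=\wedge^\alpha V\otimes S.$$
*For $k\ge0$, the bundle $\mathcal O(k)$ has no higher cohomology, and $\Gamma_k=(J^k\otimes\operatorname{sgn}^k)^W$ acts on the modules $\Phi(\mathcal O(l))$, $l\ge0$, by multiplication. The algebra $\Gamma_\bullet$ is generated by $\Gamma_1$ over $S^W$, and $X=\operatorname{Proj}\Gamma_\bullet$.*

The formula for $\wedge^\alpha\mathcal T^\vee$ combines Krug's isomorphism $(\mathcal P\otimes\wedge^\alpha V)^W\cong\wedge^\alpha\mathcal T$ with $R\!\operatorname{End}(\mathcal P)=S\rtimes W$.

Let $\Theta_0=\Phi^{-1}\kappa:\mathsf Z(\mathsf H)\to\mathsf{Perf}(X)^{\rm per}$. We use it to regard $\star$ as a product on $D(X)^{\rm per}$. By [BFN], continuous linear functors between the categories $D(\mathcal X)^{\rm per}$ are the same as kernels. So $\star$ has a kernel $\mathcal K\in D(X^3)^{\rm per}$.

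### 3.2. Periodic complexes as deformations

Let $F\in D(\mathcal X)$ be perfect. A *deformation* of $F$ is a bounded above $\mathbb C[u]$-module $\widetilde F$ in $D(\mathcal X)$ with an isomorphism $\widetilde F/u\simeq F$. We then call $\widetilde F[u^{-1}]$ a *periodic deformation* of $F$.

Suppose that $F$ is a sheaf. Its periodic deformations are exactly the periodic complexes $K$ with $\mathcal H^0(K)\cong F$ and $\mathcal H^1(K)=0$, and one recovers $\widetilde F$ as $\tau^{\le0}K$.

**Lemma 3.2.1.** *Suppose that $\widetilde F$ is trivial modulo $u^j$, where $j\ge1$.*

*(a) There is an invariant $o_j(\widetilde F)\in\operatorname{Ext}^{2j+1}_{\mathcal X}(F,F)$, of weight $(qt)^{-j}$, that vanishes exactly when $\widetilde F$ is trivial modulo $u^{j+1}$.*

*(b) The class $o_j$ commutes with pullback and pushforward, and satisfies the Leibniz rule for tensor products.*

*(c) If $\operatorname{Ext}^m(F,F)=0$ for all $m\ge2j+1$, then $\widetilde F\simeq F[u]$. In particular, every deformation of $F$ is trivial if $\operatorname{Ext}^{\ge3}(F,F)=0$.*

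*Proof.* A trivialization modulo $u^j$ is a map $F\to\widetilde F/u^j$ lifting the identity. The obstruction to lifting it further is its composite with the connecting map $\widetilde F/u^j\to u^jF[1]$, and we take this as $o_j$. It is independent of the trivialization, since automorphisms of $F[u]/u^j$ lift to $F[u]/u^{j+1}$.

Part (b) follows from the corresponding properties of connecting maps. For (c), lift the trivialization indefinitely and pass to the limit. Since $\widetilde F$ is bounded above, it is $u$-adically complete. ∎

### 3.3. The kernel of convolution

We write $\mathcal O_\Delta$ for the structure sheaf of the small diagonal in any power of $X$. On $X^{m+1}$ it is the kernel of the $m$-fold tensor product.

**Proposition 3.3.1.** *We have $\Theta_0(L^k)\simeq\mathcal O(k)$ for $k\ge0$, and $\mathcal K$ is a periodic deformation of $\mathcal O_\Delta$.*

*Proof.* By Proposition 2.4.2, $\kappa(L^k)$ is a periodic deformation of $\Phi(\mathcal O(k))$. It is trivial by Lemma 3.2.1(c), because $H^{>0}(X,\mathcal O)=0$. Fix the resulting isomorphisms, which give $\mathcal O(a)\star\mathcal O(b)\simeq\mathcal O(a+b)$ for $a,b\ge0$.

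Let $\mathcal K'$ be the kernel of $(F,G)\mapsto\Phi(F\star G)$, on $X\times X\times\mathbb A^{2n}/W$. Its cohomology sheaves are associated with the $\Gamma_\bullet\otimes\Gamma_\bullet\otimes\mathcal B$-module
$$\bigoplus_{a,b\ge0}H^*\Phi(\mathcal O(a)\star\mathcal O(b))\cong\bigoplus_{a,b\ge0}J^{a+b}\otimes\operatorname{sgn}^{a+b}.$$
Indeed, cohomology over the affine chart defined by two weight vectors of $\Gamma_1$ is the corresponding localization of this module.

A section $s$ in the first copy of $\Gamma_1$ acts by $s\star\mathrm{id}$. Since $L$ is invertible, $s\mapsto s\star\mathrm{id}$ is a bijection
$$\Gamma_1=\operatorname{Hom}^*(\mathcal O(a),\mathcal O(a+1))\longrightarrow\operatorname{Hom}^*(\mathcal O(a+b),\mathcal O(a+b+1))=\Gamma_1.$$
It is $S^W$-linear by Proposition 2.4.2. The module $\Gamma_1$ is finitely generated and torsion-free of rank one over the normal domain $S^W$. So this bijection is a nonzero scalar $\lambda_{a,b}$.

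Likewise, the second copy of $\Gamma_1$ acts by $\mu_{a,b}$ times multiplication. The two actions commute, so $\lambda_{a,b}\mu_{a+1,b}=\mu_{a,b}\lambda_{a,b+1}$. We can therefore rescale the summands to make all these scalars equal to $1$.

The module is now the one attached to the functor $\Phi(F\otimes G)$, whose kernel is the sheaf $\mathcal P$ on the diagonal. Hence $\mathcal K'$ is a periodic deformation of that sheaf. Apply $\Phi^{-1}$ in the last factor. ∎

### 3.4. Straightening the product

Put $\mathsf E_m=\operatorname{Ext}^*_{X^{m+1}}(\mathcal O_\Delta,\mathcal O_\Delta)$, the space of derived endomorphisms of the $m$-fold tensor product. Define $\partial_i:\mathsf E_m\to\mathsf E_{m+1}$ by
$$\partial_0\alpha=\mathrm{id}\otimes\alpha,\qquad \partial_i\alpha=\alpha(\dots,F_i\otimes F_{i+1},\dots),\qquad\partial_{m+1}\alpha=\alpha\otimes\mathrm{id},$$
where $1\le i\le m$ in the middle formula. Put $\delta=\sum(-1)^i\partial_i$. For $\alpha\in\mathsf E_2$, let $\alpha^{\rm op}$ be obtained by exchanging the inputs.

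**Lemma 3.4.1.** *If $\alpha\in\mathsf E_2$ satisfies $\delta\alpha=0$ and $\alpha^{\rm op}=\alpha$, then $\alpha\in\delta\mathsf E_1$.*

*Proof.* Let $\mathcal C$ be the augmented $\mathcal O_X$-algebra of functions on the derived loop space $X\times_{X^2}X$. View $X^{m+1}$ as the $m$-fold fiber product of $X^2$ over the output coordinate. Adjunction gives
$$\mathsf E_m=\operatorname{Hom}^*_X(\mathcal C^{\otimes m},\mathcal O).$$

On kernels, each $\partial_i$ is pushforward along an embedding $X^{m+1}\to X^{m+2}$ that repeats one coordinate. The inner maps repeat an input, and are induced by the multiplication of $\mathcal C$. The two outer maps repeat the output, and are induced by the augmentation.

The multiplicative Hochschild–Kostant–Rosenberg theorem [TV] gives $\mathcal C\simeq\operatorname{Sym}(\Omega_X[1])$. So the sequence
$$\mathsf E_1\xrightarrow{\ \delta\ }\mathsf E_2\xrightarrow{(\delta,\ 1-\mathrm{op})}\mathsf E_3\oplus\mathsf E_2$$
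comes from the sequence of polynomial functors
$$\operatorname{Sym}(N)\to\operatorname{Sym}(N^{\oplus2})\to\operatorname{Sym}(N^{\oplus3})\oplus\operatorname{Sym}(N^{\oplus2})$$
by putting $N=T_X[-1]$ and taking hypercohomology.

For a finite-dimensional vector space $N$, exactness in the middle says that every symmetric polynomial $2$-cocycle on the group $N^*$ is a coboundary. This holds because commutative unipotent groups in characteristic zero are vector groups. Polynomial functors in characteristic zero form a semisimple category, so the exactness is split. It therefore survives both the substitution and hypercohomology. ∎

**Lemma 3.4.2.** *Let $\gamma\in\mathsf E_1$ have degree $2j+1$ and weight $(qt)^{-j}$, where $j\ge1$. There is an invertible kernel deforming $\mathcal O_\Delta$ on $X^2$ that is trivial modulo $u^j$ and has $o_j=\gamma$.*

*Proof.* Through $\Phi$, kernels on $X^2$ are bimodules over the ordinary $\mathbb T$-graded algebra $B=S\rtimes W$. Represent $\gamma$ by a normalized homogeneous Hochschild cocycle $B^{\otimes(2j+1)}\to B$.

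Then $u^j\gamma$ defines a coderivation of degree zero on the bar construction of $B[u]$ over $\mathbb C[u]$. It commutes with the differential and lowers tensor length. Its exponential is an $A_\infty$-automorphism of $B[u]$, equal to $\mathrm{id}+u^j\gamma$ modulo $u^{j+1}$. The graph bimodule of this automorphism, or of its inverse, is the required kernel. ∎

**Proposition 3.4.3.** *There is an autoequivalence $g$ of $D(X)^{\rm per}$, whose kernel is a periodic deformation of $\mathcal O_\Delta$, such that $g^{-1}(gF\star gG)\simeq F\otimes G$ as bifunctors.*

*Proof.* Suppose that $\tau^{\le0}\mathcal K$ is trivial modulo $u^j$, and let $\alpha\in\mathsf E_2$ be its class $o_j$. This is the case for $j=1$.

The kernels of $(F\star G)\star H$ and $F\star(G\star H)$ are periodic deformations of $\mathcal O_\Delta$. By Lemma 3.2.1(b), their classes are $\partial_1\alpha+\partial_3\alpha$ and $\partial_0\alpha+\partial_2\alpha$.

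The associativity isomorphism induces an isomorphism of their truncations. Its reduction modulo $u$ is an automorphism of $\mathcal O_\Delta$, hence a scalar. So the two classes agree, and $\delta\alpha=0$. The braiding of the center gives $\alpha=\alpha^{\rm op}$ in the same way.

By Lemma 3.4.1 we can write $\alpha=-\delta\gamma$, with $\gamma$ of the same degree and weight as $\alpha$. Let $g_j$ be the autoequivalence supplied by Lemma 3.4.2. The product $g_j^{-1}(g_jF\star g_jG)$ is again associative and braided, and its class is
$$\alpha+\partial_0\gamma-\partial_1\gamma+\partial_2\gamma=0.$$
Its kernel is therefore trivial modulo $u^{j+1}$, and we can repeat the argument. Since $\mathsf E_2$ is bounded, Lemma 3.2.1(c) applies after finitely many steps. ∎

### 3.5. Completing the proof of Theorem 1.5.1

Set $\Theta=g^{-1}\Theta_0$. Property 1 is Proposition 3.4.3.

The functor $g^{-1}$ sends a vector bundle to a periodic deformation of itself. It therefore fixes $\mathcal O(k)$ and $\wedge^\alpha\mathcal T^\vee$, which have no higher self-extensions by Theorem 3.1.1. This proves property 2, and also
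$$\Theta(U_{\wedge^\alpha V})\simeq\wedge^\alpha\mathcal T^\vee.\tag{3.5.1}$$

The kernels of $g^{\pm1}$ are supported on the diagonal, so these functors preserve supports. Property 3 now follows from Theorem 2.1.1(c) and the projection formula. ∎

Since $g$ is the identity modulo $u$, it acts trivially on $\operatorname{End}^*(\mathcal O)=S^W$. By property 1, $\Theta$ then takes the action of $S^W=\operatorname{End}^*(\mathbf 1)$ on any object to multiplication by functions.

## 4. Ordinary and $y$-ified homology via Hilbert schemes

We first extend the formula of [HL] for link homology to the compact objects of $\mathsf Y$. The object $\widetilde{\mathcal F}_\beta$ is then obtained by Koszul duality.

### 4.1. Hochschild cohomology

The $R^e$-linear functor $\mathrm{HH}^j$ takes values in $R$-modules. It therefore extends to a functor $G^j$ on $\mathsf Y=\widehat{\mathsf H}\otimes_{R^e}R$, with $G^j(iM)=\mathrm{HH}^j(M)$. The endomorphisms $\xi_i$ of $iM$ act on this complex by zero.

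**Proposition 4.1.1.** *On compact objects $N\in\mathsf Y$, there is an isomorphism of functors, up to an overall shift,*
$$R\Gamma\big(X,\Theta(\mathsf{ind}\,N)\otimes\mathcal O(1)\otimes\wedge^j\mathcal T^\vee\big)\simeq G^j(N).$$

*Proof.* We first show that the character $\varepsilon$ of Theorem 2.1.1(d) is trivial in our normalization. Assume $n\ge2$ and take $M=R_{\sigma_1}$. Then $\operatorname{Hom}(M,\mathbf 1)\simeq0$, so $\operatorname{Hom}(\Theta\,\mathsf{tr}M,\mathcal O)\simeq0$.

The variety $X$ has trivial canonical bundle and is proper over $\operatorname{Spec}S^W$. Grothendieck duality therefore gives $\operatorname{Hom}(U_{\rm triv},\mathsf{tr}M)\simeq0$. On the other hand, $\mathrm{HH}_n(M)$ has cohomology $R/(x_1-x_2)$ and is computed by $U_{\operatorname{sgn}\otimes\varepsilon}$. Hence $\varepsilon$ is trivial.

We have $\mathcal O(1)\otimes\wedge^j\mathcal T^\vee=\wedge^{n-j}\mathcal T$. So (3.5.1) and Theorem 2.1.1(d) identify the two functors after composition with $i$.

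To finish, we use the method of restriction to the weight heart from [HL, §5.1]. For Soergel bimodules $M,M'$, the complex
$$\operatorname{Hom}_{\mathsf Y}(iM,iM')=R\otimes_{R^e}\operatorname{Hom}(M,M')$$
lies in nonpositive degrees, and its $H^0$ is a quotient of $\operatorname{Hom}(M,M')$. After the shift, both functors send $iM$ to a complex concentrated in degree zero. Their restrictions to these objects thus factor through the homotopy category. The isomorphism descends to that category because $i$ is full on $H^0$. Finally, these objects generate the compact objects of $\mathsf Y$, so the isomorphism extends. ∎

### 4.2. The object $\widetilde{\mathcal F}_\beta$

The Koszul algebra $R^e[h_1,\dots,h_n]$ is quasi-isomorphic to $\operatorname{End}(R_\beta)$. Hence $\operatorname{End}_{\mathsf Y}(iR_\beta)\simeq R^e[h,\xi]$. The elements
$$\vartheta_c=\sum_{i\in c}(\xi_i-h_i)$$
are closed and generate an exterior algebra $\Lambda$. Use $\vartheta_c$ in place of one $\xi_i$ from each cycle. The remaining odd generators form the Koszul complex of a regular sequence with quotient $\mathbb C[x_c]$. Thus
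$$\operatorname{End}_{\mathsf Y}(iR_\beta)\simeq\mathbb C[x_c]\otimes\Lambda.$$

The object $\mathbb C\otimes_\Lambda iR_\beta$ corresponds to the module $\mathbb C[x_c]$, and it carries an action of $\operatorname{End}_\Lambda(\mathbb C)\simeq\mathbb C[y_c]$. Let $N_\beta$ be the shift of this object for which Koszul duality gives a $\Lambda$-linear isomorphism
$$\mathbb C\otimes_{\mathbb C[y_c]}N_\beta\simeq iR_\beta.\tag{4.2.1}$$

We have $\operatorname{End}^*(N_\beta)=\mathbb C[x_c,y_c]$, and $S$ acts by $x_i\mapsto x_c$ and $y_i\mapsto y_c$ for $i\in c$. For the second formula, note that $y_i$ is the class dual to $\xi_i$, while $\partial\vartheta_c/\partial\xi_i$ is $1$ for $i\in c$ and $0$ otherwise. By (2.3.1), $S^W$ acts on $\mathsf{ind}\,N_\beta$ through the same homomorphism.

**Lemma 4.2.2.** *The object $\mathsf{ind}\,N_\beta$ belongs to $\mathsf Z(\mathsf H)$.*

*Proof.* Let $K\in\mathsf H$ be the Koszul complex of $x_1,\dots,x_n$ on $\mathbf 1$. The $\Lambda$-module $Q=\operatorname{Hom}(\mathsf{tr}K,\mathsf{tr}R_\beta)$ has finite-dimensional cohomology. Since $\mathsf{tr}K$ is compact, $\operatorname{Hom}(\mathsf{tr}K,\mathsf{ind}\,N_\beta)$ is a shift of $\mathbb C\otimes_\Lambda Q$. The graded dual of its cohomology is a shift of $\operatorname{Ext}^*_\Lambda(Q,\mathbb C)$, which is finitely generated over $\mathbb C[y_c]$.

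Symmetric polynomials of positive degree in the $y_i$ act nilpotently on this module, since $\operatorname{End}^*(\mathsf{tr}K)$ is bounded. They act through $\mathbb C[y_c]$, which is finite over $\mathbb C[y]^W$. So the module is finite-dimensional.

Up to a shift, $\operatorname{Hom}(\mathsf{tr}K,\mathsf{ind}\,N_\beta)$ is the derived reduction of $\operatorname{Hom}(\mathsf{tr}\,\mathbf 1,\mathsf{ind}\,N_\beta)$ modulo the $x_i$. The latter complex is bounded below in internal degree. By the graded Nakayama lemma it is perfect over $R$, and the criterion in the proof of Proposition 2.2.1 applies. ∎

We define $\widetilde{\mathcal F}_\beta=\Theta(\mathsf{ind}\,N_\beta)\otimes\mathcal O(1)$.

### 4.3. Completing the proof of Theorem 1.5.2

By (4.2.1), the reduction of $\widetilde{\mathcal F}_\beta$ modulo the $y_c$ is $\mathcal F_\beta$.

*(a)* The first isomorphism is Proposition 4.1.1 for $N=iR_\beta$.

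For the second, consider the $\mathbb C[x_c,y_c]$-module $C=R\Gamma(\widetilde{\mathcal F}_\beta\otimes\wedge^j\mathcal T^\vee)$. It is cohomologically bounded below, by (3.5.1) and the perfection of $\kappa(\mathsf{ind}\,N_\beta)$. Since the $y_c$ have cohomological degree two, Koszul duality recovers it from its reduction:
$$C\simeq\operatorname{Hom}_\Lambda(\mathbb C,\ \mathbb C\otimes_{\mathbb C[y_c]}C).$$
By (4.2.1) and Proposition 4.1.1, that reduction is $\mathrm{HH}^j(R_\beta)$, with $\vartheta_c$ acting by $-h_c$. The right side is therefore the complex defining $\mathrm{HY}^j(\beta)$.

*(b)* The first isomorphism is natural in $R_\beta$, and the second is $\mathbb C[x_c,y_c]$-linear. The claim follows from the descriptions of the $S^W$-action in §3.5 and §4.2.

*(c)* The kernel of $S^W\to\mathbb C[x_c,y_c]$ defines the stated locus and acts by zero on $\widetilde{\mathcal F}_\beta$. The object $\mathcal F_\beta$ is a reduction of $\widetilde{\mathcal F}_\beta$, and it is also supported on $X_0$.

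*(d)* The claim for $\mathcal F_\beta$ follows from Theorem 1.5.1. The autoequivalence $-\otimes\mathsf{res}\,L$ of $\mathsf Y$ takes $iR_\beta$ to $q^{-\binom n2}iR_{\beta\cdot\rm ft}$. Up to a shift depending only on the number of cycles, $N_\beta$ is $H^0$ of the free module over $\operatorname{End}(iR_\beta)$. Hence
$$N_\beta\otimes\mathsf{res}\,L\simeq q^{-\binom n2}N_{\beta\cdot\rm ft}.$$
Apply (2.3.1) and Theorem 1.5.1. ∎

## 5. The conjecture on flag Hilbert schemes

Call two morphisms *isomorphic* if they differ by isomorphisms of their sources and targets. In a braided category, $\mathrm{id}_M\otimes f$ and $f\otimes\mathrm{id}_M$ are always isomorphic. We find a pair $M,f$ in the Jucys–Murphy subcategory of $K^b(\mathsf{SBim}_n)$ for which they are not.

### 5.1. Conjugation by a pure braid

Let $\beta$ be a pure braid and $M=R_\beta$, so that $[d,h_i]=x_i-x_i'$. Let $K=\mathbf 1\otimes\wedge[e_1,\dots,e_n]$ be the Koszul complex with differential $\sum x_i\iota_i$, where $\iota_i=\partial/\partial e_i$.

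Using the Koszul sign rule, identify the graded objects underlying $K\otimes M$ and $M\otimes K$ with $M\otimes_{\mathbb C}\wedge[e]$. Their differentials are $d+\sum x_i\iota_i$ and $d+\sum x_i'\iota_i$, respectively. The operator
$$\eta=\sum_i h_i\iota_i$$
is nilpotent of degree $(0,0)$. The commutator $[d,\eta]=\sum(x_i-x_i')\iota_i$ commutes with $\eta$, so
$$\exp(\eta):K\otimes M\longrightarrow M\otimes K$$
is an isomorphism of complexes.

The left and right actions of $R$ agree on $C=\operatorname{Hom}(\mathbf 1,M)$. Thus $\operatorname{Hom}(\mathbf 1,K\otimes M)$ and $\operatorname{Hom}(\mathbf 1,M\otimes K)$ are the same complex $C\otimes\wedge[e]$, and $\eta$ acts on its cohomology.

**Proposition 5.1.1.** *Let $f\in\operatorname{Hom}^*(\mathbf 1,M\otimes K)$ be homogeneous, viewed as a morphism from a shift of $\mathbf 1$. Then $\mathrm{id}_M\otimes f$ and $f\otimes\mathrm{id}_M$ are isomorphic if and only if $\eta f=0$.*

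*Proof.* Bott–Samelson bimodules have two-sided duals, and the left and right mates of any morphism agree. This is the isotopy invariance of Soergel calculus [EW]. Applied termwise, it gives a two-sided dual complex $M^\vee$ and chain maps
$$\mathrm{coev}:\mathbf 1\to M^\vee\otimes M,\qquad\mathrm{ev}:M^\vee\otimes M\to\mathbf 1.$$
Both are homotopy equivalences, since $M$ is invertible. Put
$$\operatorname{rot}(f)=(\mathrm{ev}\otimes\mathrm{id}_{K\otimes M})\circ(\mathrm{id}_{M^\vee}\otimes f\otimes\mathrm{id}_M)\circ\mathrm{coev}\in\operatorname{Hom}^*(\mathbf 1,K\otimes M).$$
Tensoring on the left with $M^\vee$ shows that the two morphisms in the statement are isomorphic exactly when $f$ and $\operatorname{rot}(f)$ are.

The terms of $K$ are sums of shifts of $\mathbf 1$. So the components of $f$ are morphisms from $\mathbf 1$ to terms of $M$. Rotation fixes each such morphism, because its two mates agree. Hence $\operatorname{rot}(f)=\pm f$ in $C\otimes\wedge[e]$, with a sign depending only on the degree of $f$.

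It follows that $\operatorname{rot}(f)$ is isomorphic to the morphism $\exp(\eta)f$, with target $M\otimes K$. Degree-zero automorphisms of $\mathbf 1$ are scalars. The same holds for $M\otimes K$, because
$$\operatorname{End}^*(M\otimes K)=\operatorname{End}^*(K)=\operatorname{Ext}_R^*(\mathbb C,\mathbb C).$$
So $f$ and $\operatorname{rot}(f)$ are isomorphic exactly when $\exp(\eta)f\in\mathbb C^\times f$. As $\eta$ is nilpotent, this means $\eta f=0$. ∎

### 5.2. The third Jucys–Murphy braid

**Proposition 5.2.1.** *For $n\ge3$ and $\beta=\sigma_2\sigma_1^2\sigma_2$, the operator $\eta$ is nonzero on $\operatorname{Hom}^*(\mathbf 1,M\otimes K)$.*

*Proof.* Each additional strand contributes a free polynomial variable, which cancels against its Koszul generator. So we may take $n=3$. Write $x_{i3}=x_i-x_3$ and $y_{i3}=y_i-y_3$.

Gorsky and Hogancamp computed the $y$-ified homology of Jucys–Murphy braids [GH, §1.1]. Their result says that the dg $S$-module $(C[y],d+\sum y_ih_i)$ has cohomology, up to a shift,
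$$I=(x_{13},y_{13})\cap(x_{23},y_{23}).$$

The two ideals involve independent variables, so $I$ has the minimal free resolution $F=F_1\otimes_SF_2$. Here $F_i$ has even generators $a_i,b_i$, an odd generator $r_i$, and differential
$$Dr_i=y_{i3}a_i-x_{i3}b_i.$$
In particular $\operatorname{Ext}^{\ge3}_S(I,I)=0$. Lemma 3.2.1(c) on $\mathbb A^6$ therefore gives $C[y]\simeq F$ as dg $S$-modules, up to a shift. Consequently
$$H^*(C\otimes\wedge[e])\cong H^*(C[y]\otimes_S\mathbb C)\cong F\otimes_S\mathbb C.$$

The operators $\iota_i$ and $h_i$ are, up to sign, the actions of the classes in $\operatorname{Ext}^1_S(\mathbb C,\mathbb C)$ dual to $x_i$ and $y_i$. On $F\otimes_S\mathbb C$, these classes act by the partial derivatives $D_{x_i}$ and $D_{y_i}$ of the differential. We compute
$$D_{x_1}(r_1r_2)=-b_1r_2,\qquad D_{x_2}(r_1r_2)=r_1b_2,\qquad D_{x_3}(r_1r_2)=b_1r_2-r_1b_2.$$
The expression $D(b_1r_2)$ does not involve $y_1$, and $D(r_1b_2)$ does not involve $y_2$. So only the third summand of $\eta$ contributes, and
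$$\eta(r_1r_2)=\pm D_{y_3}(b_1r_2-r_1b_2)=\pm(a_1b_2-b_1a_2)\ne0.\qquad∎$$

### 5.3. Completing the proof of Theorem 1.5.3

Take $M$ as in Proposition 5.2.1. It is a shift of $\mathrm{FT}_3\otimes\mathrm{FT}_2^{-1}$, and $K$ is an iterated cone of shifts of $\mathbf 1$. Both lie in the subcategory of the theorem. By Propositions 5.1.1 and 5.2.1, that subcategory has no braiding.

Conjecture 1.1 of [GNR] provides an exact, fully faithful monoidal functor $\iota^*$ from the equivariant derived category of the dg flag Hilbert scheme to $K^b(\mathsf{SBim}_n)$. This functor respects gradings and sends $\det\mathcal T_k$ to $\mathrm{FT}_k$. In the $2$-periodic reading, fullness is required only after summing over the twists by $(qt)^m[2m]$, $m\in\mathbb Z$.

In either reading, morphisms coming from the source span the morphism spaces between objects of the image. In particular, some basis of linear forms in $R=\operatorname{End}^*(\mathbf 1)$ comes from the source. Its Koszul complex is $K$, so the image contains $K$ as well as $M$.

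The source is symmetric monoidal. By Proposition 5.1.1, every element of $\operatorname{Hom}^*(\mathbf 1,M\otimes K)$ that comes from it is killed by $\eta$. Such elements span, so $\eta=0$. This contradicts Proposition 5.2.1. ∎
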